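# Regression Adjustment under Network Interference: The Sharp Sparsity Threshold and Exact Optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fan, Leng and Wu (2025) showed that regression adjustment gives $\sqrt n$-inference for the average treatment effect in a graphon experiment when the average degree $d$ grows faster than $\sqrt n$. We determine what is possible throughout the range $1\ll d\ll n$. (1) Under their outcome assumptions, $\sqrt n$-consistent estimation is possible if and only if $d\gtrsim n^{1/3}$. Adding a cubic in the fraction of treated neighbors to the regression gives an asymptotically normal estimator down to this threshold. (2) With $s$ derivatives the threshold is $n^{1/s}$, and the optimal variance over all estimators is a step function of $\log n/\log d$. When expected degrees are equal, successive steps multiply the residual variance by $1,\ 3/2,\ 15/8,\dots$ (3) For every sparse degree sequence we find the asymptotic length of the shortest equal-tailed confidence interval, including the constant, and construct an interval that attains it. In very sparse networks this length depends on the arithmetic of the treatment probability.

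*Keywords:* Average Treatment Effect; Network Interference; Regression Adjustment; Sparse Graphon; Minimax Inference

## 1 Introduction

A randomized trial is run on $n$ units joined by an observed network. Unit $i$ has covariates $z_i\in\mathbb R^p$, receives an independent treatment $W_i\sim\mathrm{Bernoulli}(\pi)$ with $0<\pi<1$ fixed, and has outcome $Y_i=Y_i(W_i,W_{-i})$. The target is the average treatment effect of Fan, Leng and Wu (2025), henceforth FLW:
$$\tau=\lim_{n\to\infty}\tau_n,\qquad \tau_n=\frac1n\sum_{i=1}^n\mathbb E\{Y_i(1,W_{-i})-Y_i(0,W_{-i})\}.$$

In their model a unit responds to its own treatment and to the fraction of its neighbors that are treated. Thus $\tau$ is the effect of treatment when this fraction equals $\pi$. In a network with degrees of order $d$, the fraction fluctuates on the scale $d^{-1/2}$, and $\tau_n-\tau$ is typically of order $1/d$. An estimator centered at $\tau_n$ therefore has non-negligible bias for $\tau$ unless $d\gg\sqrt n$. Degrees in large social networks are often far smaller than this.

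### 1.1 Literature review

Lin (2013) analyzed regression adjustment without interference. Li and Wager (2022, Theorem 4) proved a central limit theorem for the difference in means under graphon interference, and asked whether efficiency results are available in that model. FLW extended the theorem to linear and kernel adjustments, and proved optimality within classes of covariate adjustments. Both papers need $d\gg\sqrt n$ to center at $\tau$.

Later limit theorems center at a finite-population effect, so the gap $\tau_n-\tau$ does not arise in them (Cattaneo, He and Yu, 2025; Park and Wager, 2026; Yu, Zhao and Liu, 2026). Kandiros, Harshaw and Sävje (2026) study design-based minimax rates on a fixed graph. Li and Lunde (2026) meet the same $\sqrt n$ degree barrier, up to a logarithm, for the mean-field limit of a spatial autoregression. This leaves the following question.

> *How accurately can $\tau$ be estimated when the degree is below $\sqrt n$?*

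Several of our tools are known. Regressors built from neighbors' treatments appear in Chin (2019) and Lu, Wang and Zhang (2024). Minimax linear weights and their duality with a modulus of continuity are due to Sacks and Ylvisaker (1978), Donoho (1994) and Armstrong and Kolesár (2018). Kolesár and Rothe (2018) treat honest inference with a discrete regressor. We also use the rescaling argument of Donoho and Low (1992), and compare sample weights with population weights in the spirit of Hirshberg and Wager (2021). Here the regressor is dependent across units, takes rational values, and has a law that collapses to a point.

### 1.2 Our contributions

1. **The sharp sparsity threshold.** Theorem 1 extends the central limit theorem of FLW from $d\gg n^{1/2}$ to $d\gtrsim n^{1/3}$, with a modified estimator and no further smoothness. Theorem 2 shows that no estimator goes further.
2. **Optimality among all estimators.** Theorem 5 shows that the variance inflation incurred below $\sqrt n$ is unavoidable. The bound is attained with no density assumption on the covariates (Theorem 4). The variance is estimated with no rank assumption on the graphon (Theorem 3).
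3. **The whole sparse range.** Theorem 6 gives the exact asymptotic half-length of the shortest equal-tailed interval for every $1\ll d\ll n$ and every $\pi$. Theorem 7 evaluates it.

For three derivatives, as in FLW, the answer is as follows. Here $A$ is the variance of the explained treatment effect, $B$ is the residual variance term, $\zeta$ is a normal quantile, and $\kappa_1\in(1,3/2]$ is explicit.

| Degree | Optimal half-length |
|---|---|
| $n^{1/2}\ll d\ll n$ | $\zeta\sqrt{(A+B)/n}$ |
| $n^{1/3}\ll d\ll n^{1/2}$ | $\zeta\sqrt{(A+\kappa_1B)/n}$ |
| $n^{2/13}\ll d\ll n^{1/3}$ | constant $\times\,(n\sqrt d)^{-3/7}$ |
| $1\ll d\ll n^{2/13}$, $\pi$ rational | constant $\times\,d^{1/4}n^{-1/2}$ |

**Notations.** Put $\pi_1=\pi$ and $\pi_0=1-\pi$. We write $a_n\ll b_n$ if $a_n/b_n\to0$, $a_n\lesssim b_n$ if $a_n=O(b_n)$, and $a_n\sim b_n$ if $a_n/b_n\to1$. Constants $c,C>0$ do not depend on $n$. The standard normal density and distribution function are $\varphi$ and $\Phi$. Throughout, $s\ge2$ and $\ell=\lceil s\rceil-1$, and
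$$[u]_s=\sup_{x\ne y}\frac{|u^{(\ell)}(x)-u^{(\ell)}(y)|}{|x-y|^{s-\ell}}.$$
The class $\mathcal H=\mathcal H(s,L)$ consists of the functions on $[0,1]$ with $[u]_s\le L$ and $|u^{(j)}|\le L$ for $1\le j\le\ell$. It contains all constants, and $u$ and $u'$ are $L$-Lipschitz for every $u\in\mathcal H$.

**Organization.** Sections 2–4 treat linear adjustment, variance estimation and nonparametric adjustment. Section 5 treats arbitrary sparsity, and Section 6 concludes. The proofs follow the references.

## 2 Regression-based Estimators

**Assumption 1 (Anonymous interference).** $Y_i=f_i(W_i,X_i)$. The *exposure* is $X_i=M_i/N_i$, where unit $i$ has $N_i$ neighbors, $M_i$ of them are treated, and $0/0=0$. The pairs $(f_i,z_i)$ are i.i.d. with law $P$. These pairs, the network with its latent variables, and the treatments are mutually independent.

**Assumption 2 (Random graph).** Given i.i.d. uniform variables $U_i$ on $[0,1]$, the edges $E_{ij}=E_{ji}$, $i<j$, are independent $\mathrm{Bernoulli}(\rho_nh(U_i,U_j))$. The graphon $h$ is symmetric, $0\le h\le c_u$, and $\bar h(x)=\int_0^1h(x,y)\,dy\ge c_l>0$. Finally, $d=n\rho_n\to\infty$.

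**Assumption 3 (Moment conditions).** The variables $z_1$ and $f_1(w,\pi)$ are square integrable, and $\mathrm{cov}(z_1)$ is invertible. The function $\delta(x)=\max_w\mathbb E\{f_1(w,x)-f_1(w,\pi)\}^2$ is bounded and tends to $0$ as $x\to\pi$.

Let $m_w(x)=\mathbb Ef_1(w,x)$, so that $\tau=m_1(\pi)-m_0(\pi)$. The assumptions of FLW imply ours; the independence and the invertibility are used in their proofs. Their assumptions also make $m_w$ three times differentiable and require $d\gg\sqrt n$.

Let $g_w(z_i)=\beta_w^\top(z_i-\mathbb Ez_1)$ be the best linear predictor of $f_i(w,\pi)-m_w(\pi)$. Define
$$\varepsilon_{wi}=f_i(w,\pi)-m_w(\pi)-g_w(z_i),\quad\sigma_w^2=\mathbb E\varepsilon_{w1}^2,\quad A=\mathrm{Var}\{g_1(z_1)-g_0(z_1)\},\quad B=\sum_w\frac{\sigma_w^2}{\pi_w}.\tag{1}$$
Theorem 2 of FLW states that, for $d\gg\sqrt n$, their estimator is asymptotically normal about $\tau$ with variance
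$$A+B+b\,\pi(1-\pi)\{m_1'(\pi)-m_0'(\pi)\}^2,$$
where $b>0$ depends on the graphon.

Our estimator is as follows. Fix an integer $J\ge0$. Within each arm $w$, regress $Y_i$ by least squares on
$$1,\quad X_i-\pi,\quad\dots,\quad(X_i-\pi)^{2J+1},\quad z_i-\bar z,$$
where $\bar z$ is the full-sample mean. Let $\hat\tau_J$ be the treated intercept minus the control intercept.

To describe its variance, let $T_\infty=\xi/\sqrt{\bar h(U)}$, with $\xi\sim N(0,1)$ independent of a uniform $U$. Put $v_J(t)=(1,t,\dots,t^{2J+1})^\top$ and $\Gamma=\mathbb Ev_J(T_\infty)v_J(T_\infty)^\top$. Define
$$\kappa_J=(\Gamma^{-1})_{11}=\max\{\Pi(0)^2:\ \Pi\text{ a polynomial},\ \deg\Pi\le2J+1,\ \mathbb E\Pi(T_\infty)^2=1\}.\tag{2}$$

**Theorem 1 (Asymptotic normality).** *Let Assumptions 1–3 hold and $\rho_n\to0$. Suppose that either*

*(a) $m_0,m_1\in\mathcal H(s,L)$ and $d^{\min(s,2J+2)}\gg n$; or*

*(b) $m_0,m_1$ are $s$ times differentiable for an integer $s\le2J+1$, and $d^s\gtrsim n$.*

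*Then $\sqrt n(\hat\tau_J-\tau)\to N(0,V_J)$ in distribution, where $V_J=A+\kappa_JB$.*

Under the outcome assumptions of FLW, case (b) applies with $J=1$ whenever $n^{1/3}\lesssim d\ll n$.

With $H_j=\int_0^1\bar h^{-j}$, we have
$$\kappa_0=1,\qquad\kappa_1=\frac{3H_2}{3H_2-H_1^2}.$$
In general, $\kappa_J$ is the sum of the squared values at $0$ of the orthonormal polynomials of $T_\infty$ of degrees $0,2,\dots,2J$. These values are nonzero by symmetry and the three-term recurrence, so $\kappa_J$ increases strictly with $J$. For constant $\bar h$, the Hermite polynomials give
$$\kappa_J=\frac{(2J+1)!!}{(2J)!!}=1,\ \tfrac32,\ \tfrac{15}8,\ \dots$$
Conditioning on $U$ in (2) shows that these values are upper bounds for every graphon.

The term containing $b$ is absent from $V_J$. This is consistent with FLW, because their optimality class does not allow the exposure as a regressor.

**Theorem 2 (Sharp threshold).** *Let Assumptions 1 and 2 hold, and let $s\ge2$ be an integer. The following are equivalent.*

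*(i) $\liminf_n d^s/n>0$.*

*(ii) Some estimator is $\sqrt n$-consistent for $\tau$ at every $P$ that satisfies Assumption 3 and has $s$ times differentiable $m_0,m_1$.*

*(iii) Some estimator is $\sqrt n$-consistent at every model $f_i(w,x)=w\,m(x)+\xi_i$, where $m\in C^s[0,1]$ and $\xi_i,z_i$ are independent standard normal.*

For $s=3$, the models in (iii) satisfy the outcome assumptions of FLW. So in their model the condition $\liminf n^{2/3}\rho_n>0$ is necessary and sufficient. The theorem requires no uniformity in $P$. All our lower bounds allow the estimator to know $h$, $\rho_n$ and the $U_i$.

## 3 Variance Estimation

All our estimators have the form
$$\hat\tau(a)=\sum_{w=0}^1(2w-1)\sum_{i=1}^n\Big\{a_{wi}(Y_i-\hat g_{wi})+\frac{\hat g_{wi}}n\Big\},\tag{3}$$
with *weights* satisfying $a_{wi}=0$ unless $W_i=w$, and $\sum_ia_{wi}=1$. For $\hat\tau_J$, the normal equations give (3) with $\hat g_{wi}=\hat\beta_w^\top z_i$, where $\hat\beta_w$ is the fitted covariate slope. The vector $a_w$ then holds the intercept weights of the regression on the powers of $X_i-\pi$ alone.

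Let $\hat A$ be the sample variance of $\hat g_{1i}-\hat g_{0i}$. Let $\hat\sigma_w^2$ be the sample variance of $Y_i-\hat g_{wi}$ in arm $w$. Set
$$\hat V=\hat A+n\sum_w\hat\sigma_w^2|a_w|_2^2 .$$

**Theorem 3.** *Under the assumptions of Theorem 1, $\hat V\to V_J$ in probability.*

Wald intervals are therefore asymptotically exact when $V_J>0$. Unlike the variance estimator of FLW, $\hat V$ needs neither a low-rank graphon nor a spectral decomposition.

**Remark 1 (Choice of $J$).** Let $\bar N$ be the average observed degree and put $\hat J=\lfloor\log n/(2\log\bar N)\rfloor$. Suppose that $\log n/\log d$ converges to a number below $s$ that is not an even integer. By Lemma 1, with probability tending to one $\hat J$ equals the $J$ for which $d^{2J}\ll n\ll d^{\min(s,2J+2)}$. This is the optimal choice by Theorems 5–7, and it does not use $s$ or $L$.

## 4 Nonparametric Adjustment

Split the units into two folds by independent fair coins. Partition $\mathbb R^p$ into cubes of side $\tilde h$, where $\tilde h\to0$ and $n\tilde h^p\to\infty$. Let $\hat g_{wi}$ be the mean outcome of the arm-$w$ units in the other fold whose covariates share a cube with $z_i$. It is $0$ if there are no such units.

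Let $\hat\tau_J^{np}$ be (3) with these fits and the weights of $\hat\tau_J$. Let $V_J^{np}=A^{np}+\kappa_JB^{np}$, where $A^{np}$ and $B^{np}$ are given by (1) with $g_w(z)=\mathbb E\{f_1(w,\pi)\mid z_1=z\}-m_w(\pi)$.

**Theorem 4.** *Under the assumptions of Theorem 1, $\sqrt n(\hat\tau_J^{np}-\tau)\to N(0,V_J^{np})$ in distribution. The corresponding $\hat V$ is consistent for $V_J^{np}$.*

The density, kernel and trimming conditions in Theorem 6 of FLW are not needed. The next result shows that the factor $\kappa_J$ cannot be reduced.

**Theorem 5 (Efficiency).** *Let Assumptions 1–3 hold, $\rho_n\to0$ and $d^{2J}\ll n$. Suppose that under $P$*
$$f_i(w,x)=G_w(z_i,x)+\varsigma_w(z_i)\xi_i,$$
*where $\xi_i\sim N(0,1)$ is independent of $z_i$, $G_w(z,\cdot)\in\mathcal H(s,L)$ for all $z$, and $\varsigma_w$ is positive and bounded.*

*There are laws $P_{n,t}$, $t\in\mathbb R$, of the same form with $L+o(1)$ in place of $L$, with $P_{n,0}=P$ and effects $\tau_{n,t}$, such that every estimator $\tilde\tau$ satisfies*
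$$\sup_{I\text{ finite}}\ \liminf_n\ \max_{t\in I}\ \mathbb E_{n,t}\,\mathcal L\big(\sqrt n\,|\tilde\tau-\tau_{n,t}|\big)\ \ge\ \mathbb E\,\mathcal L\big(|N(0,V_J^{np})|\big)$$
*for every nondecreasing $\mathcal L\ge0$. If also $n\ll d^{\min(s,2J+2)}$, then $\sqrt n(\hat\tau_J^{np}-\tau_{n,t})\to N(0,V_J^{np})$ under each $P_{n,t}$.*

## 5 Optimal Inference at Every Sparsity Level

Fix $s,L$, constants $\bar A\ge0$ and $\bar\sigma_0,\bar\sigma_1>0$, and a constant $K$ that is sufficiently large in terms of these and $p$. Let $\mathcal P$ be the class of laws with
$$m_0,m_1\in\mathcal H,\qquad A\le\bar A,\qquad\sigma_w\le\bar\sigma_w,$$
$$\mathbb E|z_1|_2^4\le K,\quad\mathrm{cov}(z_1)\succeq K^{-1}I,\quad\mathbb Ef_1(w,\pi)^4\le K,\quad\delta(x)\le K(x-\pi)^2 .$$
Here $A$ and $\sigma_w$ refer to linear adjustment.

Fix $\alpha\in(0,1)$ and put $\zeta=\Phi^{-1}(1-\alpha/2)$. The half-length of the shortest equal-tailed interval of fixed length is
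$$R_n=\inf\Big\{r:\ \text{some }\tilde\tau\text{ has }\sup_{P\in\mathcal P}\max\{\mathbb P(\tilde\tau-\tau>r),\,\mathbb P(\tilde\tau-\tau<-r)\}\le\alpha/2\Big\}.$$
With $\|u\|^2=\mathbb Eu(X_1)^2$, define the modulus
$$\Omega_n=\sup\Big\{\bar A^{1/2}\theta+u_1(\pi)+u_0(\pi):\ \theta\in\mathbb R,\ u_w\in\mathcal H,\ \theta^2+\sum_w\frac{\pi_w\|u_w\|^2}{\bar\sigma_w^2}\le\frac{\zeta^2}n\Big\}.\tag{4}$$
It depends on the network only through the law of one exposure.

For weights $a=(a_0,a_1)$, put
$$\mathrm{bias}(a_w)=\sup_{u\in\mathcal H}\Big|\sum_ia_{wi}u(X_i)-u(\pi)\Big|,\qquad\mathrm{se}(a)^2=\frac{\bar A}n+\sum_w\bar\sigma_w^2|a_w|_2^2,$$
$$Q(a)=\mathrm{bias}(a_0)+\mathrm{bias}(a_1)+\zeta\,\mathrm{se}(a)+\bar N^{1/3}|a|_\infty .$$
Let $\hat a$ minimize the convex function $Q$ over weights supported on $\{i:|X_i-\pi|\le\bar N^{-1/3}\}$. Let $\hat\tau(\hat a)$ be (3) with the covariate slopes of $\hat\tau_0$. This construction does not use $h$ or $\rho_n$.

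**Theorem 6 (Exact optimality).** *Let Assumptions 1 and 2 hold and $\rho_n\to0$. For every $\pi\in(0,1)$,*
$$R_n\sim\Omega_n .$$
*The interval $\hat\tau(\hat a)\pm Q(\hat a)$ misses $\tau$ on each side with probability at most $\alpha/2+o(1)$, uniformly over $\mathcal P$. Its half-length satisfies $Q(\hat a)\le(1+o_p(1))\Omega_n$.*

To evaluate the modulus, put
$$\bar B=\sum_w\frac{\bar\sigma_w^2}{\pi_w},\qquad\varphi_\pm=\frac{\varphi(0)}{\sqrt{\pi(1-\pi)}}\int_0^1\bar h^{\pm1/2},\qquad c_s=\sup\Big\{u(0):[u]_s\le1,\ \int_{\mathbb R}u^2\le1\Big\}.$$

**Theorem 7.** *Let Assumption 2 hold.*

*(a) If $d^{2J}\ll n\ll d^{\min(s,2J+2)}$, then $\Omega_n\sim\zeta\sqrt{(\bar A+\kappa_J\bar B)/n}$.*

*(b) If $d^s\ll n\ll d^{2s+1/2}$, then*
$$\Omega_n\sim c_sL^{\frac1{2s+1}}\Big\{\sum_w\Big(\frac{\bar\sigma_w^2}{\pi_w}\Big)^{\frac s{s+1}}\Big\}^{\frac{s+1}{2s+1}}\Big(\frac{\zeta^2}{\varphi_+\,n\sqrt d}\Big)^{\frac s{2s+1}}.$$

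*(c) If $d^{2s+1/2}\ll n$ and $\pi$ is rational with reduced denominator $q$, then $\Omega_n\sim\zeta\{q\bar B\sqrt d/(\varphi_-n)\}^{1/2}$.*

*(d) For every degree sequence, $\Omega_n\gtrsim r_n$, where*
$$r_n=\max\Big[n^{-1/2},\ \min\big\{(n\sqrt d)^{-s/(2s+1)},\ d^{1/4}n^{-1/2}\big\}\Big].$$
*If $\pi$ is rational or $n\lesssim d^{2s+1/2}$, then also $\Omega_n\lesssim r_n$.*

For rational $\pi$, the difficulty is not monotone in $d$. The worst rate is $n^{-2s/(4s+1)}$, at degrees of order $n^{2/(4s+1)}$. At smaller degrees, the units whose exposure is exactly $\pi$ carry asymptotically all the information.

**Remark 2.** Rationality cannot be dropped in (c) and (d). Suppose that $\pi$ is badly approximable, so that $|M/N-\pi|\ge c/N^2$ for all integers $M$ and $N\ge1$. Suppose also that $d\gg\log n$. A smooth bump at $\pi$ of width $c'd^{-2}$ and height $c'd^{-2s}$ lies in $\mathcal H$ for small $c'$. It vanishes at $X_1$ unless $N_1>2c_ud$, which has probability at most $e^{-cd}=o(1/n)$. Hence $\Omega_n\gtrsim d^{-2s}$, which is of larger order than $r_n$ when $d\ll n^{2/(8s+1)}$. Theorem 6 still applies.

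## 6 Conclusion

The condition $d\gg\sqrt n$ marks the first step in the optimal variance. Inference at rate $\sqrt n$ continues down to $d$ of order $n^{1/s}$, and the modulus (4) gives the optimal accuracy at every sparse degree.

Three limitations remain. Our limit theorems assume $\rho_n\to0$, so they do not replace those of FLW for dense graphs. The interval in Theorem 6 takes the bounds $s,L,\bar A,\bar\sigma_w$ as inputs. Finally, we have not treated outcome functions that depend on the latent positions $U_i$.

## References

Armstrong, T. B. and Kolesár, M. (2018). Optimal inference in a class of regression models. *Econometrica* 86, 655–683.

Cattaneo, M. D., He, Y. and Yu, R. (2025). Robust inference for the direct average treatment effect with treatment assignment interference. arXiv:2502.13238.

Chin, A. (2019). Regression adjustments for estimating the global treatment effect in experiments with interference. *J. Causal Inference* 7, 20180026.

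Donoho, D. L. (1994). Statistical estimation and optimal recovery. *Ann. Statist.* 22, 238–270.

Donoho, D. L. and Low, M. G. (1992). Renormalization exponents and optimal pointwise rates of convergence. *Ann. Statist.* 20, 944–970.

Fan, X., Leng, C. and Wu, W. (2025). Causal inference under interference: regression adjustment and optimality. arXiv:2502.06008.

Györfi, L., Kohler, M., Krzyżak, A. and Walk, H. (2002). *A Distribution-Free Theory of Nonparametric Regression.* Springer.

Hirshberg, D. A. and Wager, S. (2021). Augmented minimax linear estimation. *Ann. Statist.* 49, 3206–3227.

Kandiros, V., Harshaw, C. and Sävje, F. (2026). A design-based minimax theory for network experiments. arXiv:2608.04909.

Kolesár, M. and Rothe, C. (2018). Inference in regression discontinuity designs with a discrete running variable. *Amer. Econ. Rev.* 108, 2277–2304.

Li, S. and Wager, S. (2022). Random graph asymptotics for treatment effect estimation under network interference. *Ann. Statist.* 50, 2334–2358.

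Li, W. and Lunde, R. (2026). Central limit theorems and network-free inference for heterogeneous spatial autoregressions on sparse graphons. arXiv:2610.40630.

Lin, W. (2013). Agnostic notes on regression adjustments to experimental data. *Ann. Appl. Stat.* 7, 295–318.

Lu, X., Wang, Y. and Zhang, Z. (2024). Adjusting auxiliary variables under approximate neighborhood interference. Preprint.

Park, B. and Wager, S. (2026). Treatment effect estimation under convergent network interference. arXiv:2603.25032.

Sacks, J. and Ylvisaker, D. (1978). Linear estimation for approximately linear models. *Ann. Statist.* 6, 1122–1137.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes.* Springer.

Yu, H., Zhao, A. and Liu, H. (2026). Unbiased treatment effect estimation under network interference via neighborhood-excluded cross-fitting. arXiv:2609.23284.

# SUPPLEMENTARY MATERIAL

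## Proofs

Let $\mathcal D$ be the $\sigma$-field generated by the $U_i$, the graph and the treatments. Given $\mathcal D$, the pairs $(f_i,z_i)$ are still i.i.d. Let $\mu_n$ be the law of $X_1$. Write $I_{wi}=1\{W_i=w\}$, and
$$\mu_n\phi=\mathbb E\phi(X_1),\qquad\hat\mu_w\phi=\frac1{n\pi_w}\sum_iI_{wi}\phi(X_i).$$
Since $W_i$ is independent of $X_i$, we have $\mathbb E\hat\mu_w\phi=\mu_n\phi$. Put
$$T(x)=\Big\{\frac d{\pi(1-\pi)}\Big\}^{1/2}(x-\pi),\qquad\lambda_*=(n\sqrt d)^{-1/(2s+1)},\qquad\epsilon=(2c_ud)^{-1/3},\qquad\mathcal N=[\pi-\epsilon,\pi+\epsilon].$$

Let $p_J(t)=e_1^\top\Gamma^{-1}v_J(t)$. By symmetry, $p_J$ is even and has degree at most $2J$. It satisfies $p_J(0)=\mathbb Ep_J(T_\infty)^2=\kappa_J$.

Fix a smooth function $\chi$ supported in $(-1,1)$, with $0\le\chi\le\chi(0)=1$. Throughout, $n$ is large. An estimator is set to zero on the event, of vanishing probability, that it is undefined. Lemmas 1–6 are proved at the end and do not use the theorems.

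### Proof of Theorem 1

**Step 1 (weights).** By Lemmas 1(b) and 2, $\hat\Gamma_w=\hat\mu_w\{v_J(T)v_J(T)^\top\}\to\Gamma$ in probability. Rescaling the regressors does not change the intercept, so
$$a_{wi}=\frac{I_{wi}}{n\pi_w}\,e_1^\top\hat\Gamma_w^{-1}v_J(T(X_i)).\tag{5}$$
Thus $\sum_ia_{wi}\Pi(X_i)=\Pi(\pi)$ for every polynomial $\Pi$ of degree at most $2J+1$, and
$$n\pi_w|a_w|_2^2=(\hat\Gamma_w^{-1})_{11}\to\kappa_J\quad\text{in probability}.\tag{6}$$
The fourth moments of $v_J(T(X_1))$ are bounded, so $|a_w|_\infty=O_p(n^{-3/4})$. Also
$$n\sum_ia_{wi}^2\delta(X_i)\le O_p(1)\,\hat\mu_w(|v_J(T)|_2^2\,\delta)=o_p(1),$$
by Cauchy–Schwarz and $\|\delta\|\to0$. Hence Lemma 3 applies.

**Step 2 (bias).** Write $m_w=\Pi+r$, where $\Pi$ is a Taylor polynomial at $\pi$.

In case (a), take degree $\min(\ell,2J+1)$. Then $|r(x)|\le L|x-\pi|^{\min(s,2J+2)}$.

In case (b), take degree $s$. Then $|r(x)|/|x-\pi|^s$ is bounded and tends to $0$ as $x\to\pi$.

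In both cases Lemma 1 gives $n\|r\|^2\to0$. Therefore
$$\Big|\sum_ia_{wi}m_w(X_i)-m_w(\pi)\Big|\le|a_w|_2\Big\{\sum_ir(X_i)^2\Big\}^{1/2}=o_p(n^{-1/2}).$$

**Step 3 (normality).** Lemma 3 now gives $\sqrt n(\hat\tau_J-\tau)=\sqrt n\,Z(a)+o_p(1)$. Given $\mathcal D$, the variable $\sqrt n\,Z(a)$ is a linear combination of i.i.d. centered square-integrable vectors. Its largest coefficient is $o_p(1)$, and its squared coefficients sum to $O_p(1)$. So Lindeberg's condition holds in probability. By (6), the conditional variance tends to $A+\kappa_JB$. ∎

### Proof of Theorem 2

**(i) implies (ii).** Use $\hat\tau_{\lfloor s/2\rfloor}$ when $d\le n^{3/4}$; Theorem 1(b) applies along these $n$. Use the difference in means otherwise.

To analyze the latter, let $\phi=m_w-m_w(\pi)$. Then $|\phi(x)-m_w'(\pi)(x-\pi)|\le C(x-\pi)^2$. By Lemmas 1 and 2, $\hat\mu_w\phi$ has mean $O(1/d)$ and variance $O(\rho_n/d)=O(1/n)$. Given $\mathcal D$, the errors $Y_i-m_{W_i}(X_i)$ are independent and centered, with bounded variances. So each arm mean equals $m_w(\pi)+O_p(n^{-1/2})$.

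**(ii) implies (iii)** by inclusion.

**(iii) implies (i).** Let $\tilde\tau_n$ be as in (iii). For integers $k\ge1$, set
$$F_k=\{m\in C^s[0,1]:\ \mathbb P_m(\sqrt n\,|\tilde\tau_n-m(\pi)|>k)\le1/4\text{ for all }n\ge k\}.$$
For fixed $n$, the law $\mathbb P_m$ is continuous in $m$ in total variation. Hence $F_k$ is closed, by Fatou's lemma. These sets cover the Banach space $C^s[0,1]$. By Baire's theorem, some $F_k$ contains a ball about some $m$.

Let $u_n$ be the bump in Lemma 4(c). For a small fixed $\eta>0$, we have $m+\eta u_n\in F_k$ for all large $n$. The Kullback–Leibler divergence between $\mathbb P_m$ and $\mathbb P_{m+\eta u_n}$ is $n\pi\eta^2\|u_n\|^2/2$, which is at most $1/8$ for small $\eta$. By Pinsker's inequality, their total variation distance is at most $1/4$.

Under $\mathbb P_m$, the estimator is thus within $k/\sqrt n$ of $m(\pi)$ with probability at least $3/4$. It is within $k/\sqrt n$ of $m(\pi)+\eta u_n(\pi)$ with probability at least $1/2$. These events intersect, so
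$$\frac{2k}\eta\ge\sqrt n\,u_n(\pi)=\min\{(n/d^s)^{1/(4s+2)},\,d^{1/4}\}.$$
Since $d\to\infty$, the ratio $n/d^s$ is bounded. ∎

### Proof of Theorems 3 and 4

Lemma 3 covers the nonparametric fit, so the proof of Theorem 1 also gives the limit law in Theorem 4.

For either fit, Lemma 3 shows that $\hat g_{wi}$ equals $g_w(z_i)$ plus a constant, up to an error whose empirical mean square is $o_p(1)$. The errors $f_i(w,X_i)-f_i(w,\pi)$ also have mean square $o_p(1)$, because $\mu_n\delta\to0$. By the triangle inequality and the law of large numbers, $\hat A$ and $\hat\sigma_w^2$ are consistent. Now apply (6). ∎

### Proof of Theorem 5

Write $V=V_J^{np}$ and $\psi(z)=G_1(z,\pi)-G_0(z,\pi)-\tau$. Let $\psi_n$ be $\psi1\{|\psi|\le n^{1/4}\}$ minus its mean. Define $P_{n,t}$ by multiplying the law of $z$ by $1+tn^{-1/2}\psi_n(z)$, and adding
$$(2w-1)\,t\,n^{-1/2}\,\frac{\varsigma_w^2(z)}{\pi_w}\,p_J(T(x))$$
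to $G_w(z,x)$. This is a polynomial in $x$ with coefficients $O(d^J/\sqrt n)=o(1)$, so $P_{n,t}$ has the stated form. Since $\psi_n\to\psi$ in $L^2$ and $p_J(0)=\kappa_J$,
$$\sqrt n(\tau_{n,t}-\tau)\to t\Big\{\mathbb E\psi^2+\kappa_J\sum_w\frac{\mathbb E\varsigma_w^2}{\pi_w}\Big\}=tV.$$

Put $\nu_i=n^{-1/2}(2W_i-1)\varsigma_{W_i}(z_i)p_J(T(X_i))/\pi_{W_i}$. The law of the design does not depend on $t$. So the log-likelihood ratio against $P$ is
$$\sum_i\log\{1+tn^{-1/2}\psi_n(z_i)\}+t\sum_i\nu_i\xi_i-\frac{t^2}2\sum_i\nu_i^2 .$$
By Lemmas 1 and 2, $\mathbb E(\sum_i\nu_i^2\mid\mathcal D)\to\kappa_JB^{np}$ in probability, and the conditional variance is $O_p(1/n)$. Given $\mathcal D$ and the covariates, $\sum_i\nu_i\xi_i$ is normal with variance $\sum_i\nu_i^2$. Expanding the logarithm, the log-likelihood ratio equals $t\Lambda_n-t^2V/2+o_p(1)$, where
$$\Lambda_n=n^{-1/2}\sum_i\psi(z_i)+\sum_i\nu_i\xi_i\to N(0,V).$$

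We now use the local asymptotic minimax theorem (van der Vaart and Wellner, 1996, Theorem 3.11.5). For a locally asymptotically normal family with information $V$ and a parameter with derivative $V$, it gives the stated inequality with variance $V^2/V=V$.

For the last claim, (5) shows that $a_w$ is within $o_p(n^{-1/2})$ in Euclidean norm of the vector with entries $I_{wi}p_J(T(X_i))/(n\pi_w)$. Hence $\sqrt n(\hat\tau_J^{np}-\tau)=\Lambda_n+o_p(1)$ under $P$. Le Cam's third lemma finishes the proof. ∎

### Proof of Theorem 6

**Step 1 (lower bound).** Take $(\theta,u_0,u_1)$ satisfying the constraint in (4) strictly, with objective value $\tau^*>0$. Define $P_\pm$ by $z_i\sim N(\pm\theta e_1,I)$ and
$$f_i(1,x)=\pm u_1(x)+\bar A^{1/2}z_{i1}+\bar\sigma_1\xi_i,\qquad f_i(0,x)=\mp u_0(x)+\bar\sigma_0\xi_i,$$
with independent $\xi_i\sim N(0,1)$. Both $\theta$ and $|u_w(\pi)|\le\|u_w\|+L\|x-\pi\|$ are $o(1)$. So $P_\pm\in\mathcal P$, and the effects are $\pm\tau^*$.

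Given $\mathcal D$, the data are equivalent to a Gaussian vector with identity covariance and mean $\pm\nu$, where
$$|\nu|_2^2=n\theta^2+\sum_i\frac{u_{W_i}(X_i)^2}{\bar\sigma_{W_i}^2},\qquad\mathbb E|\nu|_2^2<\zeta^2 .$$
The function $\Phi(-y)$ is convex and decreasing for $y\ge0$. By the Neyman–Pearson lemma and Jensen's inequality, the two errors of any test between $P_\pm$ sum to at least
$$2\,\mathbb E\Phi(-|\nu|_2)>2\Phi(-\zeta)=\alpha .$$
If some $r<\tau^*$ were admissible in the definition of $R_n$, the test $1\{\tilde\tau>0\}$ would have both errors at most $\alpha/2$. Hence $R_n\ge\Omega_n$.

**Step 2 (comparison weights).** Let $\gamma_0,\gamma_1$ be the functions in Lemma 6. Fix $w$ and drop it from the notation $\gamma_w$, $\hat\mu_w$. With $v=(1,T)^\top1_{\mathcal N}$, define
$$\hat c=(\hat\mu\,vv^\top)^{-1}(\hat\mu-\mu_n)(\gamma v),\qquad a_{wi}=\frac{I_{wi}}{n\pi_w}\{\gamma(X_i)-\hat c^\top v(X_i)\}.$$
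Then $\sum_ia_{wi}v(X_i)=\mu_n(\gamma v)$. In particular, the weights sum to one.

By Lemmas 1 and 2, $\hat\mu\,vv^\top\to\mathrm{diag}(1,H_1)$ in probability, and $|\hat c|_2=O_p(\rho_n^{1/2}\|(1+|T|)\gamma\|)$. By (8), $\|\gamma\|\le C\sqrt n\,\Omega_n$. On $\mathcal N$ we have $|T|\le Cd^{1/6}$. Together with (9), these facts give
$$|\hat c|_2=o_p(\sqrt n\,\Omega_n)\qquad\text{and}\qquad|\hat c|_2=O_p(d^{2/3}\Omega_n).$$
We now bound the three parts of $Q(a)$.

*Largest weight.* By (9),
$$d^{1/3}|a_w|_\infty\le\frac{Cd^{1/3}}n\big(\sup|\gamma|+d^{1/6}|\hat c|_2\big)=o_p(\Omega_n).$$

*Standard error.* By Lemma 2 and (9),
$$\hat\mu\gamma^2=\|\gamma\|^2+O_p(\rho_n^{1/2}\sup|\gamma|\,\|\gamma\|)=\|\gamma\|^2+o_p(n\Omega_n^2).$$
Hence $|a_w|_2\le\|\gamma\|/\sqrt{n\pi_w}+o_p(\Omega_n)$.

*Bias.* For $u\in\mathcal H$, write
$$r(x)=u(x)-u(\pi)-u'(\pi)(x-\pi)=\int u''(y)k_y(x)\,dy.$$
Here $|u''|\le L$ almost everywhere, and $k_y(x)=|x-y|\,1\{y\text{ lies between }\pi\text{ and }x\}$. The weights match $\gamma$ on affine functions, so
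$$\sum_ia_{wi}u(X_i)-\mu_n(\gamma u)=(\hat\mu-\mu_n)(\gamma r)-\hat c^\top\hat\mu(vr).$$
Uniformly in $u$, the first term is at most $L\int_{\mathcal N}|(\hat\mu-\mu_n)(\gamma k_y)|\,dy$ in absolute value. By Lemma 2, this integral has expectation at most
$$C\epsilon^2\rho_n^{1/2}\|\gamma\|\le Cd^{-1/6}\Omega_n .$$
Since $|r|\le CT^2/d$, the second term is $O_p(|\hat c|_2/d)=o_p(\Omega_n)$, also uniformly in $u$. Thus $\mathrm{bias}(a_w)\le\mathrm{bias}(\gamma_w)+o_p(\Omega_n)$.

With probability tending to one, $\bar N\le2c_ud$, and then $a$ satisfies the support constraint. By (8),
$$Q(\hat a)\le Q(a)\le(1+o_p(1))\Omega_n .$$
This statement involves only the design, so it is uniform over $\mathcal P$.

**Step 3 (coverage).** Write $\mathrm{se}=\mathrm{se}(\hat a)$. The weights $\hat a$ are supported where $\delta(X_i)\le K\bar N^{-2/3}$. So Lemma 3 gives, uniformly over $\mathcal P$,
$$|\hat\tau(\hat a)-\tau-Z(\hat a)|\le\mathrm{bias}(\hat a_0)+\mathrm{bias}(\hat a_1)+o_p(\mathrm{se}).$$
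Given $\mathcal D$, the variable $Z(\hat a)$ is a sum of independent centered terms with total variance at most $\mathrm{se}^2$. Their absolute third moments sum to at most $C|\hat a|_\infty\mathrm{se}^2$. Here we used $|\hat a|_\infty\ge1/n$ and $|\hat a_w|_2^2\ge1/n$.

If $|\hat a|_\infty\le\bar N^{-1/6}\mathrm{se}$, Lyapunov's theorem shows that every limit law of $Z(\hat a)/\mathrm{se}$ is centered normal with variance at most one. Otherwise, the last term of $Q(\hat a)$ exceeds $\bar N^{1/6}\mathrm{se}$, and Chebyshev's inequality makes the error probability vanish. Hence, for every $\eta\ge0$ and either sign,
$$\limsup_n\ \sup_{\mathcal P}\ \mathbb P\{\pm(\hat\tau(\hat a)-\tau)>(1+\eta)Q(\hat a)\}\le\Phi(-(1+\eta)\zeta).$$
Taking $\eta=0$ gives the coverage claim. For $\eta>0$, the right side is below $\alpha/2$. With Step 2, this gives $R_n\le(1+\eta)^2\Omega_n$ for large $n$. ∎

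### Proof of Theorem 7

We use the following consequence of Cauchy–Schwarz. Subject to $\theta^2+\sum_w\pi_wy_w^2/\bar\sigma_w^2\le\zeta^2/n$,
$$\max\{\bar A^{1/2}\theta+\sqrt\kappa\,(y_0+y_1)\}=\zeta\sqrt{(\bar A+\kappa\bar B)/n}.\tag{7}$$

**(a)** Write $u\in\mathcal H$ as $\Pi+r$, as in Step 2(a) of the proof of Theorem 1. Then $\|r\|=o(n^{-1/2})$ uniformly in $u$. By (2) and Lemma 1(b),
$$|u(\pi)|\le(\sqrt{\kappa_J}+o(1))(\|u\|+\|r\|).$$
So (7) gives the upper bound.

For the lower bound, take $u_w$ to be multiples of $p_J(T(x))$ of order $n^{-1/2}$. They lie in $\mathcal H$ because $d^J/\sqrt n\to0$. They satisfy $u_w(\pi)/\|u_w\|\to\sqrt{\kappa_J}$.

**(b)** Here $1/d\ll\lambda_*\ll d^{-1/2}$. Also $n\lambda_*^{2s}=1/(\lambda_*\sqrt d)$ and $n^{-1/2}\ll\lambda_*^s$, so $\theta$ is negligible. Rescale by $\tilde u(y)=\lambda_*^{-s}u(\pi+\lambda_*y)$, which preserves $[\cdot]_s$. Then $n\|u\|^2=\int\tilde u^2\,d\nu_n$, where $\nu_n$ is the law of $(X_1-\pi)/\lambda_*$ divided by $\lambda_*\sqrt d$. By Lemma 1(d), $\nu_n$ converges vaguely to $\varphi_+$ times Lebesgue measure. We claim that
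$$\frac{\Omega_n}{\lambda_*^s}\to\sup\Big\{\tilde u_0(0)+\tilde u_1(0):\ [\tilde u_w]_s\le L,\ \varphi_+\sum_w\frac{\pi_w}{\bar\sigma_w^2}\int_{\mathbb R}\tilde u_w^2\le\zeta^2\Big\}.$$

For the upper bound, Lemma 4(a) bounds the rescaled feasible functions and their first $\ell$ derivatives on intervals that grow to $\mathbb R$. By Arzelà–Ascoli they have locally uniform subsequential limits. By vague convergence, these limits are feasible for the limit problem.

For the lower bound, take functions feasible for the limit problem. They and their first $\ell$ derivatives are bounded, by the proof of Lemma 4(a) with Lebesgue measure on unit intervals. The same argument shows that $c_s<\infty$. By Lemma 4(b), we can make the functions compactly supported and strictly feasible at an arbitrarily small loss. Undoing the rescaling gives functions feasible in (4) for large $n$. This proves the claim.

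By scaling,
$$\sup\Big\{\tilde u(0):[\tilde u]_s\le L,\ \int\tilde u^2\le y\Big\}=c_sL^{1/(2s+1)}y^{s/(2s+1)}.$$
Optimizing the allocation between the two arms by Hölder's inequality gives the stated constant.

**(c)** We have $|u(\pi)|\le\|u\|/\sqrt{\mu_n\{\pi\}}$ for all $u$. So (7) and Lemma 1(e) give the upper bound.

For the lower bound, let $\lambda=1/(2qc_ud)$ and $u(x)=\chi((x-\pi)/\lambda)$. If $N_1\le2c_ud$ and $X_1\ne\pi$, then $|X_1-\pi|\ge\lambda$. Thus $\|u\|^2=\mu_n\{\pi\}+O(1/d)\sim\mu_n\{\pi\}$. The multiples of $u$ required in (7) are $O(d^{1/4}n^{-1/2})=o(\lambda^s)$, so they lie in $\mathcal H$.

**(d)** Constants give $\Omega_n\gtrsim n^{-1/2}$. A small multiple of the bump in Lemma 4(c) gives the rest of the lower bound.

For the upper bound, Lemma 4(a) gives
$$\Omega_n\lesssim\lambda^s+(n\lambda\sqrt d)^{-1/2}\qquad\text{for }C_1/d\le\lambda\le d^{-1/2}.$$
Take $\lambda=d^{-1/2}$ if $n\le d^s$. Take $\lambda=\max(\lambda_*,C_1/d)$ if $d^s<n\lesssim d^{2s+1/2}$. For rational $\pi$, the upper bound in (c) holds for every degree sequence and covers the remaining case. ∎

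## Lemmas

**Lemma 1 (One exposure).** *Under Assumption 2:*

*(a) $\mathbb P(|X_1-\pi|>y)\le2e^{-cdy^2}$, $\ \mathbb E(X_1-\pi)=O(e^{-cd})$, and $\bar N/d\to\int\bar h$ in probability.*

*(b) $T(X_1)\to T_\infty$ in distribution, with all moments.*

*(c) Every interval $\mathcal I$ of length $\lambda\ge1/d$ has $\mu_n(\mathcal I)\le C\lambda\sqrt d$. If $\lambda\ge4/(c_ld)$ and $\mathcal I\subset[\pi-d^{-1/2},\pi+d^{-1/2}]$, then $\mu_n(\mathcal I)\ge c\lambda\sqrt d$.*

*(d) If $1/d\ll\lambda\ll d^{-1/2}$ and $y_1<y_2$ are fixed, then $\mu_n[\pi+\lambda y_1,\pi+\lambda y_2]\sim\varphi_+(y_2-y_1)\lambda\sqrt d$.*

*(e) If $\pi$ has reduced denominator $q$, then $\mu_n\{\pi\}\sim\varphi_-/(q\sqrt d)$.*

*Proof.* Given $U_1$, we have $N_1\sim\mathrm{Bin}(n-1,\rho_n\bar h(U_1))$. Given $(U_1,N_1)$, we have $M_1\sim\mathrm{Bin}(N_1,\pi)$. By Chebyshev's inequality, $N_1/d\to\bar h(U_1)$ in $L^2$. The event $c_ld/2\le N_1\le2c_ud$ fails with probability $O(1/d)$.

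(a) For $y\le1$, Hoeffding's inequality bounds the tail by
$$2\,\mathbb Ee^{-2N_1y^2}\le2\exp\{-(n-1)\rho_nc_l(1-e^{-2y^2})\}.$$
For $y>1$ the tail is zero. Next, $\mathbb E(X_1-\pi)=-\pi\,\mathbb P(N_1=0)$. The limit of $\bar N/d$ follows from the $L^2$ convergence and the law of large numbers for $\bar h(U_i)$.

(b) Apply the central limit theorem given $(U_1,N_1)$. Part (a) supplies uniform integrability.

(c), (d) The exceptional probability $O(1/d)$ is $o(\lambda\sqrt d)$, so we may restrict $N_1$ to the range above. The interval $N_1\mathcal I$ contains $N_1\lambda$ integers, up to an error of at most one. By the local de Moivre–Laplace theorem, each has conditional probability at most $C/\sqrt{N_1}$. The probability is at least $c/\sqrt{N_1}$ within $O(\sqrt{N_1})$ of $\pi N_1$. It is $(1+o(1))\varphi(0)/\sqrt{\pi(1-\pi)N_1}$ within $o(\sqrt{N_1})$ of $\pi N_1$. Sum these probabilities and average over $N_1$.

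(e) For $N_1\ge1$, the event $X_1=\pi$ requires $q\mid N_1$. It then has the last probability just stated. Put $y=\rho_n\bar h(U_1)$. If $\rho_n\to0$, then for each nontrivial $q$th root of unity $\omega$,
$$|\mathbb E(\omega^{N_1}\mid U_1)|\le e^{-c(n-1)y(1-y)}\to0 .$$
So $\mathbb P(q\mid N_1\,|\,U_1)\to1/q$, and the claim follows. Part (e) is asserted and used only for $\rho_n\to0$, which holds whenever $d^{2s+1/2}\lesssim n$. ∎

**Lemma 2 (Dependence between exposures).** *Under Assumptions 1 and 2, every $\phi$ satisfies $\mathrm{Var}(\hat\mu_w\phi)\le C\rho_n\|\phi\|^2$.*

*Proof.* Let $\phi_i=\phi(X_i)$, and let $\mathcal V$ be generated by the pairs $V_j=(U_j,W_j)$. Given $\mathcal V$, the edges are independent, and $\phi_i$ and $\phi_j$ share only the edge $E_{ij}$. Put $v_{ij}=\mathrm{Var}\{\mathbb E(\phi_i\mid E_{ij},\mathcal V)\mid\mathcal V\}$. Then
$$|\mathrm{Cov}(\phi_i,\phi_j\mid\mathcal V)|\le\frac{v_{ij}+v_{ji}}2,\qquad\sum_{j\ne i}v_{ij}\le\mathrm{Var}(\phi_i\mid\mathcal V),$$
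the latter by Bessel's inequality. Hence $\mathbb E\,\mathrm{Var}(\hat\mu_w\phi\mid\mathcal V)\le2\|\phi\|^2/(n\pi_w^2)$.

Write $\mathbb E(\phi_i\mid\mathcal V)=\mathbb E(\phi_i\mid U_i)+\Delta_i$. The variables $I_{wi}\mathbb E(\phi_i\mid U_i)$ are i.i.d., and $1/n\le\rho_n$. By Minkowski's inequality, it remains to prove that $\mathbb E\Delta_1^2\le c_u\rho_n\|\phi\|^2$.

Realize the edges as $E_{1j}=1\{\omega_j\le\rho_nh(U_1,U_j)\}$, with independent uniform $\omega_j$. Fix $U_1$ and $\omega=(\omega_j)$. Expand $\phi_1=\sum_S\phi_S$ in its Hoeffding decomposition with respect to $V_2,\dots,V_n$.

The function $\phi_1$ does not depend on $V_j$ when $\omega_j>c_u\rho_n$. So $\phi_S=0$ unless $\omega_j\le c_u\rho_n$ for all $j\in S$. For $S\ne\emptyset$, Cauchy–Schwarz gives
$$(\mathbb E_\omega\phi_S)^2\le c_u\rho_n\,\mathbb E_\omega\phi_S^2 .$$
Finally, $\Delta_1=\sum_{S\ne\emptyset}\mathbb E_\omega\phi_S$, and these terms are orthogonal given $U_1$. Summing over $S$ proves the bound. ∎

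**Lemma 3 (Expansion).** *Let Assumptions 1–3 hold and $\rho_n\to0$. Use the linear fit of Section 2 or the nonparametric fit of Section 4, with the corresponding $g_w$ and $\varepsilon_{wi}$. Then $n^{-1}\sum_i\{\hat g_{wi}-g_w(z_i)-b_w\}^2=o_p(1)$ for some $b_w$ not depending on $i$.*

*If the weights are $\mathcal D$-measurable and $\sum_ia_{wi}^2\delta(X_i)=o_p(|a_w|_2^2)$, then*
$$\hat\tau(a)-\tau=\sum_w(2w-1)\Big\{\sum_ia_{wi}m_w(X_i)-m_w(\pi)\Big\}+Z(a)+o_p(|a_0|_2+|a_1|_2),$$
*where*
$$Z(a)=\sum_i\Big\{\frac{g_1(z_i)-g_0(z_i)}n+a_{1i}\varepsilon_{1i}-a_{0i}\varepsilon_{0i}\Big\},\qquad\mathrm{Var}\{Z(a)\mid\mathcal D\}=\frac An+\sum_w\sigma_w^2|a_w|_2^2 .$$
*For the linear fit, the expansion is uniform over $\mathcal P$ whenever the hypothesis on $\delta$ is.*

*Proof.* The variance formula holds because $a_{0i}a_{1i}=0$, and each $\varepsilon_{wi}$ is uncorrelated with $g_0(z_i)$ and $g_1(z_i)$.

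Put $e_{wi}=f_i(w,X_i)-f_i(w,\pi)$. If $\hat g_{wi}$ is replaced by $g_w(z_i)$ in (3), the expansion holds exactly with remainder
$$\sum_w(2w-1)\sum_ia_{wi}\{e_{wi}-\mathbb E(e_{wi}\mid\mathcal D)\}.$$
Each inner sum has conditional variance at most $\sum_ia_{wi}^2\delta(X_i)$, so this remainder is negligible.

Put $o_i=1/n-a_{wi}$. Then $\sum_io_i=0$ and $|o|_2\le|a_w|_2$. It remains to show that
$$\sum_io_i\{\hat g_{wi}-g_w(z_i)\}=o_p(|a_w|_2).$$

*Linear fit.* Centering does not affect the slope, so use the regressors $v_J(T(X_i))$ and $z_i-\mathbb Ez_1$. Normalize sums over arm $w$ by $n\pi_w$. The two diagonal blocks of the Gram matrix converge to $\Gamma$ and $\mathrm{cov}(z_1)$, by Lemmas 1 and 2 and the law of large numbers. The off-diagonal block has conditional mean zero and conditional variance $O_p(1/n)$.

The cross moment of $Y_i$ with $v_J(T(X_i))$ is $O_p(1)$. Its cross moment with $z_i-\mathbb Ez_1$ converges to $\mathrm{cov}(z_1,f_1(w,\pi))$, because $n^{-1}\sum_ie_{wi}^2=o_p(1)$. Thus $\hat\beta_w\to\beta_w$ in probability, and
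$$(\hat\beta_w-\beta_w)^\top\sum_io_i(z_i-\mathbb Ez_1)=o_p(|a_w|_2).$$
On $\mathcal P$, each step follows from Markov's or Chebyshev's inequality with uniform constants.

*Nonparametric fit.* Condition on $\mathcal D$ and the split. Fix a training fold with $n'$ units in arm $w$; then $n'/n\to\pi_w/2$ in probability. The fit is linear in the responses $f_j(w,\pi)+e_{wj}$.

The responses $f_j(w,\pi)$ are i.i.d. For i.i.d. square-integrable responses and any covariate law $P_z$, the cubic partitioning estimate is consistent in $L^2(P_z)$ when $\tilde h\to0$ and $n'\tilde h^p\to\infty$ (Györfi et al., 2002, Theorem 4.2). So this part of the fit converges to $m_w(\pi)+g_w$.

For the responses $e_{wj}$, use Jensen's inequality within each cube, together with the bound $y\,\mathbb E\{1+\mathrm{Bin}(n'-1,y)\}^{-1}\le1/n'$. The expected squared $L^2(P_z)$ norm of this part of the fit is at most $\sum_j\delta(X_j)/n'=o_p(1)$.

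So the error $D=\hat g_w-m_w(\pi)-g_w$ is $o_p(1)$ in $L^2(P_z)$. It is conditionally independent of the covariates in the evaluation fold $F$, which gives the mean-square claim. It also gives
$$\sum_{i\in F}o_iD(z_i)=\Big(\int D\,dP_z\Big)\sum_{i\in F}o_i+o_p(|a_w|_2).$$
Given $\mathcal D$, the sum $\sum_{i\in F}o_i$ has mean zero and variance $|o|_2^2/4$ over the random split. So the first term is also $o_p(|a_w|_2)$. ∎

**Lemma 4 (Smooth functions).**

*(a) Let $C_1=4(2\ell+1)/c_l$ and $C_1/d\le\lambda\le d^{-1/2}$. For $u\in\mathcal H$, $|x-\pi|\le d^{-1/2}$ and $0\le j\le\ell$,*
$$\lambda^j|u^{(j)}(x)|\le C\{\lambda^s+\|u1_{\mathcal N}\|(\lambda\sqrt d)^{-1/2}\}.$$

*(b) Suppose that $[u]_s\le L$, and $u,\dots,u^{(\ell)}$ are bounded by $C$ on $[-k,k]$. Then $[u\,\chi(\cdot/k)]_s\le L+o(1)$ as $k\to\infty$, uniformly in such $u$.*

*(c) Let $\lambda=\max(\lambda_*,1/d)$ and $u_n(x)=(n\lambda\sqrt d)^{-1/2}\chi((x-\pi)/\lambda)$. Then $n\|u_n\|^2$, $[u_n]_s$ and the derivatives of $u_n$ of order at most $s$ are bounded. Also $u_n(\pi)=\min(\lambda_*^s,\ d^{1/4}n^{-1/2})$.*

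*Proof.* (a) Choose an interval of length $\lambda$ that contains $x$ and lies within $d^{-1/2}$ of $\pi$. Cut it into $2\ell+1$ equal pieces. By Lemma 1(c), each odd-numbered piece contains a point at which $|u|\le C\|u1_{\mathcal N}\|(\lambda\sqrt d)^{-1/2}$. These $\ell+1$ points are separated by at least $\lambda/(2\ell+1)$. At each of them, $u$ differs from its Taylor polynomial of degree $\ell$ at $x$ by at most $L\lambda^s$. Lagrange interpolation now bounds the coefficients of that polynomial.

(b) Apply Leibniz's rule to the $\ell$th derivative. The term $u^{(\ell)}\chi(\cdot/k)$ has $(s-\ell)$-Hölder constant at most $L+Ck^{-(s-\ell)}$. Every other term has supremum and Lipschitz constant $O(1/k)$.

(c) The height of $u_n$ is at most $\lambda^s$, which bounds the derivatives and the seminorm. Lemma 1(c) bounds $n\|u_n\|^2$. ∎

**Lemma 5 (Localization).** *Let $\Omega_n'$ be (4) with $\|u_w1_{\mathcal N}\|$ in place of $\|u_w\|$. Then $\Omega_n'\le(1+o(1))\Omega_n$.*

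*Proof.* Take a triple feasible for $\Omega_n'$. The functions $u_w$ are uniformly bounded, since they are Lipschitz and $\mu_n(\mathcal N)\to1$.

If $d\ge\log^4n$, Lemma 1(a) gives $n\|u_w1_{\mathcal N^c}\|^2\le Cn\,e^{-cd^{1/3}}\to0$. Multiplying the triple by $1-o(1)$ makes it feasible in (4).

If $d<\log^4n$, apply Lemma 4(a) with $\lambda=C_1/d$. It gives $|u_w^{(j)}(x)|\le Cd^{j-s}$ for $|x-\pi|\le d^{-1/2}$ and $j\le\ell$. Now apply Lemma 4(b) to $y\mapsto d^su_w(\pi+y/d)$, with $k=\sqrt d$. It shows that
$$u_w(x)\,\chi(\sqrt d\,(x-\pi))\in\mathcal H(s,L+o(1)).$$
This function has the same value at $\pi$ as $u_w$, and its norm is at most $\|u_w1_{\mathcal N}\|$. Again multiply the triple by $1-o(1)$. ∎

**Lemma 6 (Population weights).** *Let $\rho_n\to0$, and write $\mathrm{bias}(\gamma)=\sup_{u\in\mathcal H}|\mu_n(\gamma u)-u(\pi)|$. There are functions $\gamma_0,\gamma_1$ that vanish outside $\mathcal N$, have $\mu_n\gamma_w=1$, and satisfy*
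$$\sum_w\mathrm{bias}(\gamma_w)+\frac\zeta{\sqrt n}\Big\{\bar A+\sum_w\frac{\bar\sigma_w^2\|\gamma_w\|^2}{\pi_w}\Big\}^{1/2}\le(1+o(1))\Omega_n,\tag{8}$$
$$\sqrt d\,\sup|\gamma_w|=o(n\Omega_n),\qquad\rho_n^{1/2}\|(1+|T|)\gamma_w\|=o(\|\gamma_w\|).\tag{9}$$

*Proof.* **Case $d>n^{2/3}$.** Take $\gamma_w=1_{\mathcal N}/\mu_n(\mathcal N)$. By Lemma 1, its bias is $O(1/d)=o(n^{-1/2})$, and $\|\gamma_w\|\to1$. Using constant functions in (4) gives $\Omega_n\ge\zeta\sqrt{(\bar A+\bar B)/n}$. This proves (8), and (9) follows from $\rho_n\to0$.

**Case $d\le n^{2/3}$.** For $y=(\theta,u_0,u_1)\in\mathbb R\times\mathcal H^2$, let $F(y)$ be the objective in (4), and put
$$\langle y,y'\rangle=\theta\theta'+\sum_w\frac{\pi_w}{\bar\sigma_w^2}\,\mu_n(u_wu_w'1_{\mathcal N}),$$
where primes denote a second triple. By Arzelà–Ascoli, the supremum $\Omega_n'$ is attained at some $y^*=(\theta^*,u_0^*,u_1^*)$.

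The point $0$ is strictly feasible. So there is a Lagrange multiplier $\eta\ge0$ such that $y^*$ maximizes $F(y)-\eta\langle y,y\rangle/2$ over $\mathbb R\times\mathcal H^2$. Since $F$ is unbounded on constants, $\eta>0$. Therefore $\langle y^*,y^*\rangle=\zeta^2/n$. Differentiating along the segment from $y^*$ to $y$ gives
$$F(y)-\eta\langle y^*,y\rangle\le\Omega_n'-\eta\zeta^2/n\qquad\text{for all }y.$$

Set $\gamma_w=\eta\pi_w\bar\sigma_w^{-2}u_w^*1_{\mathcal N}$. The left side becomes
$$(\bar A^{1/2}-\eta\theta^*)\theta+\sum_w\{u_w(\pi)-\mu_n(\gamma_wu_w)\}.$$
The number $\theta$ and the constant terms of the $u_w$ are unrestricted, so $\eta\theta^*=\bar A^{1/2}$ and $\mu_n\gamma_w=1$. Since $\mathcal H=-\mathcal H$, we also get
$$\sum_w\mathrm{bias}(\gamma_w)\le\Omega_n'-\eta\zeta^2/n .$$
The expression in braces in (8) equals $\eta^2\langle y^*,y^*\rangle=\eta^2\zeta^2/n$. So the left side of (8) is at most $\Omega_n'$, and Lemma 5 proves (8). The same inequality gives $\eta\le Cn\Omega_n$.

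Lemma 4(a) with $\lambda=d^{-1/2}$ gives
$$|u_w^*(\pi)|+d^{-1/2}|(u_w^*)'(\pi)|\le C(d^{-1}+n^{-1/2}).$$
By Taylor's theorem and $d\le n^{2/3}$,
$$\sup_{\mathcal N}|u_w^*|\le C\{d^{1/6}(d^{-1}+n^{-1/2})+d^{-2/3}\}=o(d^{-1/2}).$$
This proves the first part of (9). The second follows from $|T|\le Cd^{1/6}$ on $\mathcal N$ and $\rho_n^{1/2}d^{1/6}\le n^{-1/18}$. ∎
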